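\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\shA}{\mathscr{A}}
\newcommand{\shE}{\mathscr{E}}
\newcommand{\shF}{\mathscr{F}}
\newcommand{\shH}{\mathscr{H}}
\newcommand{\shI}{\mathscr{I}}
\newcommand{\shJ}{\mathscr{J}}
\newcommand{\shL}{\mathscr{L}}
\newcommand{\shS}{\mathscr{S}}
\newcommand{\shY}{\mathscr{Y}}
\renewcommand{\O}{\mathscr{O}}
\newcommand{\lieg}{\mathfrak{g}}
\newcommand{\lieu}{\mathfrak{u}}
\newcommand{\Vect}{\operatorname{Vec}}
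\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\naif}{\text{\rm naif}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title[Prescribed categories of vector bundles]
{Proper varieties with prescribed categories of vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the tensor categories that consist of all vector bundles on some proper variety in characteristic zero: they are the categories cut out by a descent condition on a projective variety. We deduce that the representations of an affine algebraic group form such a category if and only if the identity component has no additive quotient. The vector bundles on a quotient stack from geometric invariant theory also form such a category, and here the variety can be chosen normal. As an application, we find a normal proper variety for which the map from the $K$-group of vector bundles to that of perfect complexes is neither injective nor surjective.
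\end{abstract}

\maketitle
\tableofcontents

%===========================================================
\section*{Introduction}

Let $X$ be a proper variety over an algebraically closed field $k$ of characteristic zero, and let $\Vect(X)$ be its category of vector bundles. An ample invertible sheaf makes this category very large. In particular $X$ then has the \emph{resolution property}: each coherent sheaf is a quotient of a vector bundle. Totaro \cite{Totaro 2004} asked whether this remains true for all separated schemes. Perling and Schr\"oer \cite{PS} proposed, with some reservation, the conjecture that a proper scheme of dimension $n$ always carries bundles of rank $n$ with arbitrarily large top Chern number.

There is evidence in low dimension. Surfaces have the resolution property, by Schr\"oer and Vezzosi \cite{SV} and Gross \cite{Gross}, and Mathur and Schr\"oer \cite{MS} established it away from codimension three. The conjecture is proved for toric threefolds in \cite{PS}. In the other direction, Payne \cite{Payne} found proper toric threefolds whose \emph{toric} bundles of rank at most three are trivial; see Cristancho \cite{Cristancho} for recent work on this theme. Voisin \cite{Voisin} showed that the resolution property fails for certain non-algebraic complex tori.

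Behind these questions lies a more general one: \emph{which categories occur as $\Vect(X)$ for a proper variety $X$?} The purpose of this paper is to answer it. It turns out that one can prescribe, with great freedom, the complete list of vector bundles together with their maps, extensions and tensor products. The most concrete instance is the following classification (Theorem \ref{groups}).

\begin{maintheorem}
Let $G$ be an affine algebraic group. There is a proper variety $X$ with a $G$-torsor whose associated bundle functor
$$
\Rep(G)\lra\Vect(X)
$$
is an equivalence if and only if $G^0$ has no quotient isomorphic to $\GG_a$. For reductive $G$, the variety $X$ can be chosen normal.
\end{maintheorem}

The varieties of Godeaux and Serre, and their generalizations by Ekedahl \cite{Ekedahl}, approximate classifying spaces in a range of cohomological degrees (compare \cite{Totaro 1999}). Being projective, they have many bundles that do not come from representations. The varieties above have exactly the same vector bundles as $BG$, in every rank.

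For semisimple $G$ we get varieties with infinitely many indecomposable bundles, but only finitely many of each rank. For $G=\GG_m$, every bundle is a sum of powers of one line bundle, as on the projective line. This has a consequence for the comparison between the $K$-groups of vector bundles and of perfect complexes, which goes back to \cite{SGA6}, Expos\'e IV: the natural map \emph{need not be injective}, even for normal proper varieties (Corollary \ref{K-groups}).

For reductive groups, $BG$ may be replaced by much more general stacks (Corollary \ref{stacks realized}).

\begin{maintheorem}
Let a reductive group $G$ act linearly on a normal projective variety $W$, and let $\shS$ be one of the stacks $[W/G]$ or $[W^{ss}/G]$, assumed nonempty. Then $\Vect(\shS)$ is equivalent, as an exact tensor category, to $\Vect(X)$ for some normal proper variety $X$.
\end{maintheorem}

Both statements rest on our main result, Theorem \ref{main}. Consider a diagram $Y\leftarrow Z\ra B$ of projective schemes in which $Y$ is a variety and the direct image of $\O_Z$ on $B$ is $\O_B$. Write $\Vect(Y;Z/B)$ for the category of those bundles on $Y$ whose pullback to $Z$ comes from $B$. This generalizes the categories of bundles that are free on a closed subscheme, which Perling and Schr\"oer use in \cite{PS}, Section 2.

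\begin{maintheorem}
An exact tensor category is equivalent to $\Vect(X)$ for some proper variety $X$ if and only if it is equivalent to some $\Vect(Y;Z/B)$. If $Y$ and $Z$ are normal, then $X$ can be chosen normal.
\end{maintheorem}

The point is that no contractibility is required of $Z$. Its image may, for example, move in a family covering $Y$. The idea of the proof is borrowed from homotopy theory. We rewrite the descent condition in terms of two morphisms $Y\leftarrow Y'\ra Y''$ and form an algebraic double mapping cylinder. With $\PP^1$ as the interval, this would create a host of new bundles. We therefore construct a proper toric variety $T$ on which all vector bundles are trivial, and use $T$ as the interval. The existence of $T$ already gives negative answers to Totaro's question and to the conjecture in \cite{PS}. Our varieties have large dimension, and we make no attempt to minimize it.

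The sections build on each other in the following way. Section \ref{Ruled} compares the splitting types of a bundle along two curves on a quadric surface. Section \ref{Threefold} applies this to a toric threefold on which the second Chern character detects triviality. In Section \ref{Sections} we contract sections of toric bundles, which yields both the interval $T$ and the cylinders. The main result is proved in Section \ref{Descent}. Sections \ref{Stacks} and \ref{Groups} find descent conditions that cut out the bundles on a quotient stack and the representations of a group. Section \ref{Examples} treats examples and $K$-groups.

\medskip
\emph{Conventions.} Schemes are of finite type over $k$, varieties are integral and separated, and reductive groups may be disconnected. We write $\PP(V)$ for the space of lines in $V$. Equivalences are $k$-linear tensor equivalences that preserve and reflect short exact sequences.

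A \emph{contraction} is a proper morphism $f:X\ra Y$ with $\O_Y=f_*\O_X$. Then $f^*:\Vect(Y)\ra\Vect(X)$ is fully faithful and reflects exactness. A bundle $\shE$ \emph{descends along $f$} if it lies in the essential image. This holds if and only if $\shE$ is free on the preimages of the members of some open covering of $Y$. It also holds if and only if $f_*\shE$ is locally free and $f^*f_*\shE\ra\shE$ is bijective, so it can be tested after faithfully flat base change. Cohomology and base change gives:
\begin{itemize}
\item[$(*)$] If $f$ is proper and flat, and the closed fibers have $h^0(\O)=1$ and $h^1(\O)=0$, then $f$ is a contraction, and every bundle that is trivial on the closed fibers descends along $f$.
\end{itemize}

%===========================================================
\section{Splitting types on ruled surfaces}
\label{Ruled}

The \emph{type} of a bundle $\bigoplus\O(a_i)$ on $\PP^1$ is the vector $a=(a_1,\ldots,a_r)$, with entries in decreasing order. We write $\langle a,b\rangle$ for the standard scalar product and $|a|^2=\langle a,a\rangle$. On a smooth projective surface, $\ch_2=(c_1^2-2c_2)/2$ is regarded as a number.

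\begin{proposition}
\label{quadric}
Let $\shE$ be a vector bundle on $\PP^1\times\PP^1$, with coordinates $s,t$. Let $a$ be its type on the curve $st=c$ for general $c\in k$, and $b$ its type on the diagonal $s=t$. Then
$$
2\ch_2(\shE)\leq\langle a,b\rangle-\tfrac12|a|^2.
$$
\end{proposition}

\begin{proof}
Blowing up the two base points of the pencil $st=c$ gives a ruling $S\ra\PP^1$. Let $f$ be the class of a fiber and $h$ the pullback of the class $(1,1)$. Then $h^2=h\cdot f=2$ and $f^2=0$. By the Hodge Index Theorem, the orthogonal complement of $h,f$ is negative definite. Projecting a rational divisor class $\xi$ onto the span of $h,f$ we obtain
\begin{equation}
\label{hodge}
\xi^2\leq(\xi\cdot f)(\xi\cdot h)-\tfrac12(\xi\cdot f)^2.
\end{equation}

Extend the Harder--Narasimhan filtration on the generic fiber to a filtration $0=\shE_0\subset\ldots\subset\shE_l=\shE_S$ with torsion-free quotients $\shF_i=\shE_i/\shE_{i-1}$. Let $r_i$ be the rank of $\shF_i$, and put
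$$
\xi_i=c_1(\shF_i)/r_i,\qquad\alpha_i=\xi_i\cdot f,\qquad x_i=\xi_i\cdot h.
$$
Then $\alpha_1>\ldots>\alpha_l$, and $a$ has the entry $\alpha_i$ with multiplicity $r_i$. Lemma \ref{bogomolov} below, applied to the endomorphism bundle of $\shF_i^{\vee\vee}$, gives
$2\ch_2(\shF_i)\leq2\ch_2(\shF_i^{\vee\vee})\leq r_i\xi_i^2$. Together with (\ref{hodge}) this yields
$$
2\ch_2(\shE)\leq\sum r_i\alpha_ix_i-\tfrac12|a|^2.
$$

Let $n_j$ be the rank of $\shE_j$, and set $D_j=\sum_{i\leq j}r_ix_i$ and $B_j=b_1+\ldots+b_{n_j}$. On a general curve of class $(1,1)$, the bundle $\Lambda^{n_j}\shE$ has an invertible subsheaf of degree $D_j$, coming from $\shE_j$. By semicontinuity the same is true on the diagonal. Hence $D_j\leq B_j$, with equality for $j=l$. Summation by parts gives
$$
\sum r_i\alpha_ix_i=\sum_{j<l}(\alpha_j-\alpha_{j+1})D_j+\alpha_lD_l
\leq\sum_{j<l}(\alpha_j-\alpha_{j+1})B_j+\alpha_lB_l=\langle a,b\rangle,
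$$
and the proposition follows.
\end{proof}

The lemma invoked above is an elementary case of Bogomolov's inequality. We include a proof because the case of equality is also needed.

\begin{lemma}
\label{bogomolov}
Let $\pi:S\ra R$ be a morphism from a smooth projective surface onto a smooth curve, with general fiber $\PP^1$. Let $\shE$ be a vector bundle that is trivial on the general fiber and has numerically trivial determinant. Then $\ch_2(\shE)\leq0$, and if equality holds, $\shE$ descends along $\pi$.
\end{lemma}

\begin{proof}
Let $r$ be the rank. Riemann--Roch on $S$ and on $R$ gives
$$
r\chi(\O_S)+\ch_2(\shE)=\chi(\shE)=r\chi(\O_R)+\deg\pi_*\shE-\operatorname{length}R^1\pi_*\shE.
$$
Since $\chi(\O_S)=\chi(\O_R)$, we get $\deg\pi_*\shE\geq\ch_2(\shE)$, and likewise $\deg\pi_*(\shE^\vee)\geq\ch_2(\shE)$. The pairing $\pi_*\shE\otimes\pi_*(\shE^\vee)\ra\O_R$ is generically perfect, so the sum of the two degrees is at most zero. This proves the inequality. In case of equality, both degrees vanish. The determinant of $\pi^*\pi_*\shE\ra\shE$ is then a nonzero section of a numerically trivial line bundle, so it has no zeros.
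\end{proof}

%===========================================================
\section{A toric threefold}
\label{Threefold}

We now arrange three quadric surfaces so that Proposition \ref{quadric} can be applied cyclically. The configuration is modeled on the six long edges of Jessen's icosahedron \cite{Jessen}. Our reference for toric geometry is \cite{Fulton}.

Let $N=\ZZ^3$, with standard basis $e_1,e_2,e_3$, and let $\gamma(x,y,z)=(z,x,y)$. Together with the sign changes of coordinates, $\gamma$ generates a group of order $24$. Consider the cones
\begin{align*}
\sigma_0&=\langle(\pm4,\pm1,12),\ (\pm1,\pm12,4)\rangle_{\RR_{\geq0}},\\
\tau_0&=\langle(4,1,12),\ (12,4,1),\ (1,12,4)\rangle_{\RR_{\geq0}}.
\end{align*}
The first is the cone over the convex octagon with vertices $(\pm\frac13,\pm\frac1{12})$, $(\pm\frac14,\pm3)$ in the plane $z=1$. It has six images under the group, and $\tau_0$ has eight.

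These fourteen cones are the maximal cones of a complete fan $\Delta$. To check this, note that there are two facets up to symmetry. The one spanned by $(4,\pm1,12)$ belongs to $\sigma_0$ and $\gamma\sigma_0$, which lie on opposite sides of the plane $z=3x$. The one spanned by $(4,1,12)$ and $(1,12,4)$ belongs to $\sigma_0$ and $\tau_0$, which lie on opposite sides of the plane $47z=140x+4y$. Neither is a facet of a third cone. Hence the number of cones containing a general point of $\RR^3$ is constant, and near $e_3$ it equals one. The fan has the combinatorial type of a truncated cube. In particular, each ray lies in exactly three maximal cones.

Let $F$ be the proper toric threefold with fan $\Delta$.

\begin{theorem}
\label{threefold}
\begin{enumerate}
\item Every rational piecewise linear function on $\Delta$ is linear. Thus $\Pic(F)=0$.
\item Let $\shE$ be a vector bundle on $F$ with $\ch_2(\psi^*\shE)=0$ for all morphisms $\psi:S\ra F$ from smooth projective surfaces. Then $\shE$ is trivial.
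\end{enumerate}
\end{theorem}

\begin{proof}
Let $\shE$ be any vector bundle on $F$. Write $\lambda\mapsto\lambda^u$ for the one-parameter subgroup given by $u\in N$. For $x$ in the torus, $\lambda\mapsto\lambda^{e_i}x$ extends to a morphism $\PP^1\ra F$. There is a dense open subset $U$ of the torus such that the type $a_i$ of the pullback of $\shE$ is independent of $x\in U$, for $i=1,2,3$.

Put $u=(0,3,1)$ and $v=(0,-3,1)$. Then $u,v\in\sigma_0$ and $u,-v\in\gamma^2\sigma_0$, and $\Delta$ is centrally symmetric. So for fixed $x\in U$, the map $(s,t)\mapsto s^ut^vx$ extends to a morphism $\varphi_1:\PP^1\times\PP^1\ra F$. Since $u-v=6e_2$ and $u+v=2e_3$, the bundle $\varphi_1^*\shE$ has type $6a_2$ on the general curve $st=c$ and type $2a_3$ on the diagonal. Proposition \ref{quadric} gives
$$
2\ch_2(\varphi_1^*\shE)\leq12\langle a_2,a_3\rangle-18|a_2|^2.
$$
Cyclic permutation yields two further morphisms $\varphi_2,\varphi_3$ and two further inequalities. Adding them and using $2\langle a_i,a_j\rangle\leq|a_i|^2+|a_j|^2$, we obtain
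\begin{equation}
\label{cyclic}
\sum_{i=1}^3\ch_2(\varphi_i^*\shE)\leq-3\left(|a_1|^2+|a_2|^2+|a_3|^2\right).
\end{equation}

(1) An ample line bundle would violate (\ref{cyclic}), so $F$ is not projective. Around a ray $\rho$, a piecewise linear function differs by a linear function from one that is pulled back from a complete plane fan with three rays. Hence it is strictly convex across all three walls containing $\rho$, or strictly concave across all three, or linear across all three. The graph of rays and walls is connected, so the same alternative holds at every ray. The first two would make $F$ projective.

(2) The hypothesis and (\ref{cyclic}) give $a_3=0$. Consider $\mu:\PP^1\times U\ra F$, $(\lambda,x)\mapsto\lambda^{e_3}x$. It maps $\{0\}\times U$ to the fixed point $x_0$ belonging to $\sigma_0$. By $(*)$, the bundle $\mu^*\shE$ descends to $U$. Comparing its restrictions to $\lambda=0$ and $\lambda=1$ we get an isomorphism
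$$
\beta:\shE(x_0)\otimes_k\O_U\lra\shE|U.
$$
Let $R\ra F$ be a morphism from a smooth projective curve whose image meets $U$. After blowing up points of $\PP^1\times R$ that do not lie over $U$, the map $\mu$ induces a morphism $S\ra F$. By (1) and Lemma \ref{bogomolov}, $\shE_S$ descends to $R$. The sections $\lambda=0$ and $\lambda=1$ of $S\ra R$ now show that the pullback of $\beta$ extends to an isomorphism on all of $R$.

If $\beta$ or $\beta^{-1}$ had a pole along a prime divisor of $F$, it would have a pole on a suitable curve through a general point of this divisor. So there are no poles. As $F$ is normal, $\beta$ extends to a trivialization of $\shE$.
\end{proof}

%===========================================================
\section{Contraction of sections in toric bundles}
\label{Sections}

In this section $F$ is at first an arbitrary proper toric variety of positive dimension, with character lattice $M$. Let $Z$ be a projective variety. Choose a line bundle on $Z$ for each member of a basis of $M$, and define $\shL_m$ for $m\in M$ by tensor products. The schemes
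$$
\tilde X_\sigma=\Spec_Z\bigoplus_{m\in\check\sigma\cap M}\shL_m
$$
glue to a Zariski locally trivial fibration $q:\tilde X\ra Z$ with fiber $F$. Each maximal cone $\sigma$ gives a section $s_\sigma:Z\ra\tilde X_\sigma$, and the other sections are disjoint from $\tilde X_\sigma$.

Suppose that for each maximal cone we are given a contraction $p_\sigma:Z\ra Y_\sigma$ onto a projective variety, such that
\begin{equation}
\label{ampleness}
\shL_m\text{ is $p_\sigma$-ample for all nonzero }m\in\check\sigma\cap M.
\end{equation}
The identity of $Z$ is always an admissible choice for $p_\sigma$.

\begin{proposition}
\label{cylinder}
There is a birational contraction $\pi:\tilde X\ra X$ onto a proper variety such that each $\pi\circ s_\sigma$ factors over $p_\sigma$. If $Z$ is normal, so is $X$. If all vector bundles on $F$ are trivial, then $\Vect(X)$ is equivalent to the category of bundles on $Z$ that descend along every $p_\sigma$.
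\end{proposition}

\begin{proof}
For each maximal cone put $X_\sigma=\Spec_{Y_\sigma}\bigoplus_{m\in\check\sigma\cap M}p_{\sigma*}\shL_m$. This contains $Y_\sigma$ as a closed subscheme. We claim that $\tilde X_\sigma\ra X_\sigma$ is a contraction of varieties, which induces an isomorphism between the complements of $s_\sigma(Z)$ and $Y_\sigma$.

We may check this over an affine open set $\Spec(A)\subset Y_\sigma$. Choose $m_1,\ldots,m_n\in M$ spanning $\check\sigma$ such that each $\shL_{m_i}$ is very ample over $A$. For each $i$, choose finitely many sections that embed $Z_A$ into a projective space over $A$. These sections are functions on $\tilde X_{\sigma,A}$, and they define a finite morphism to $Z_A\times\Aff^l$. The resulting morphism to $\Aff^l_A$ is thus proper. The preimage of the zero section is $s_\sigma(Z_A)$. All other fibers are finite, because a nonzero block of coordinates determines the image point in $Z_A$. Since $X_{\sigma,A}$ is the Stein factorization of this morphism, the claim follows.

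Gluing the $X_\sigma$ to the complement of the sections in $\tilde X$ gives an integral scheme $X$ and a contraction $\pi$. As $\tilde X$ is proper and $\pi$ is proper and surjective, $X$ is separated and proper. Normality passes from $Z$ to $\tilde X$ and then to $X$.

Now assume that all bundles on $F$ are trivial. We have $H^1(F,\O_F)=0$, so $q^*$ is an equivalence by $(*)$. It remains to see when $q^*\shE$ descends along $\pi$. If it does, then $\shE=s_\sigma^*q^*\shE$ descends along $p_\sigma$. Conversely, if $\shE$ comes from $Y_\sigma$, then $q^*\shE|\tilde X_\sigma$ comes from $X_\sigma$, because $\tilde X_\sigma\ra Y_\sigma$ factors over $X_\sigma$.
\end{proof}

The first use of this construction is to make the second Chern character vanish on the threefold of Section \ref{Threefold}. The calculation is a variant of the description of equivariant Chern classes by piecewise polynomials, for which see \cite{KP}.

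\begin{theorem}
\label{interval}
There is a proper toric variety $T$ of positive dimension on which every vector bundle is trivial.
\end{theorem}

\begin{proof}
Let $F$ be the threefold of Section \ref{Threefold}. In the interior of each maximal cone $\sigma$ choose three linearly independent lattice vectors $u_i$, $i\in I_\sigma$. Let $I$ be the disjoint union of the index sets, and put
$$
Z=(\PP^2)^I,\qquad\shL_m=\O_Z\bigl((\langle m,u_i\rangle)_{i\in I}\bigr).
$$
Let $p_\sigma$ be the projection that forgets the factors indexed by $I_\sigma$. Then (\ref{ampleness}) holds, and we obtain $\pi:\tilde X\ra T$. The variety $\tilde X$ is toric and the construction is equivariant, so the normal variety $T$ is toric. Let $\shE$ be the pullback to $\tilde X$ of a vector bundle on $T$. It suffices to show that $\shE$ is trivial.

Write $V=A^1(Z)_\QQ$, with the basis of hyperplane classes $h_i$. Then $A^2(Z)_\QQ=\Sym^2V$. We regard $M_\QQ$ as a subspace of $V$ via $m\mapsto c_1(\shL_m)=\sum\langle m,u_i\rangle h_i$. Put $c_\sigma=\ch_2(s_\sigma^*\shE)\in\Sym^2V$. Since $s_\sigma^*\shE$ descends along $p_\sigma$, the polynomial $c_\sigma$ does not involve the variables $h_i$ with $i\in I_\sigma$.

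Let $\omega=\sigma\cap\sigma'$ be a wall, and $m_\omega$ a generator of $\omega^\perp\cap M$. The corresponding invariant curve defines a $\PP^1$-bundle $C_\omega\subset\tilde X$ over $Z$. It has the disjoint sections $s_\sigma,s_{\sigma'}$, whose normal bundles have classes $\pm m_\omega$. By the projective bundle formula there is $\lambda_\omega\in V$ with
\begin{equation}
\label{wall}
\ch_2(\shE|C_\omega)=q^*c_{\sigma'}+q^*\lambda_\omega\cdot[s_\sigma(Z)],
\qquad c_\sigma-c_{\sigma'}=\pm m_\omega\lambda_\omega.
\end{equation}

\medskip
{\bf Claim 1:} The classes $\ch_2(\shE|C_\omega)$ vanish.
By (\ref{wall}), all differences $c_\sigma-c_{\sigma_0}$ lie in $M_\QQ\cdot V$. Their images in
$$
(M_\QQ\cdot V)/\Sym^2M_\QQ=M_\QQ\otimes(V/M_\QQ)
$$
are linear maps $N_\QQ\ra V/M_\QQ$ that agree on the walls. They form a piecewise linear map vanishing on $\sigma_0$, which is zero by Theorem \ref{threefold}(1). So for any two distinct maximal cones, $c_\sigma-c_{\sigma'}$ lies in $\Sym^2M_\QQ$. In other words,
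$$
c_\sigma-c_{\sigma'}=\sum_{i,j\in I}\beta(u_i,u_j)h_ih_j
$$
for a symmetric bilinear form $\beta$ on $N_\QQ$. For $i\in I_\sigma$ and $j\in I_{\sigma'}$, the monomial $h_ih_j$ occurs neither in $c_\sigma$ nor in $c_{\sigma'}$, whence $\beta(u_i,u_j)=0$. Both triples of vectors are bases, so $\beta=0$. Thus all $c_\sigma$ coincide. The common polynomial involves no variable and is therefore zero. Now (\ref{wall}) gives $\lambda_\omega=0$ and the claim.

\medskip
{\bf Claim 2:} The bundle $\shE$ is trivial on each closed fiber $F_z=q^{-1}(z)$.
Let $D\subset F$ be the invariant surface given by a ray $\rho$. Choose $m\in\rho^\perp\cap M$ and $i\in I$ with $\langle m,u_i\rangle\neq0$, and a line $\ell\subset Z$ through $z$ in the direction of the $i$-th factor. On the $D$-bundle over $\ell$, the character $m$ is a rational section of $q^*\shL_m^{-1}$ whose divisor is supported on the $C_\omega$. Hence a nonzero multiple of the fiber $D_z$ is rationally equivalent to a cycle on the union of the $C_\omega$. By Claim 1, $\ch_2(\shE)$ has degree zero on $D_z$. The invariant surfaces generate $A_2(F_z)$, so the projection formula and Theorem \ref{threefold}(2) prove the claim.

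\medskip
By $(*)$ we have $\shE=q^*\shE_0$, and $\shE_0=s_\sigma^*\shE$ descends along every $p_\sigma$. So $\shE_0\simeq r_\sigma^*\shE_0$, where $r_\sigma:Z\ra Z$ replaces the coordinates indexed by $I_\sigma$ with constants. The composite of all $r_\sigma$ is a constant map, hence $\shE_0$ is trivial.
\end{proof}

\begin{remark}
The variety $T$ has dimension $3+14\cdot6=87$. The ideal sheaf of a closed point has no nonzero global section, so it is not a quotient of a vector bundle.
\end{remark}

%===========================================================
\section{Descent conditions}
\label{Descent}

Let $Y$ be a projective variety. A \emph{descent condition} on $Y$ is a diagram
$$
Y\stackrel{h}{\longleftarrow}Z\stackrel{g}{\lra}B
$$
of projective schemes in which $g$ is a contraction. Let $\Vect(Y;Z/B)\subset\Vect(Y)$ be the full subcategory of those $\shE$ for which $h^*\shE$ descends along $g$. It inherits tensor products and short exact sequences from $\Vect(Y)$. The schemes $Z$ and $B$ may be non-reduced or disconnected, so finitely many conditions can be combined into one by disjoint union. For a closed subscheme $Z\subset Y$ and $B=\Spec H^0(Z,\O_Z)$ we recover the category $\Vect_Z(Y)$ of \cite{PS}.

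\begin{theorem}
\label{main}
\begin{enumerate}
\item For every descent condition there is a proper variety $X$ with an equivalence $\Vect(X)\simeq\Vect(Y;Z/B)$. If $Y$ and $Z$ are normal, $X$ can be chosen normal.
\item For every proper variety $X$ there is a descent condition on a projective variety $Y$ with an equivalence $\Vect(X)\simeq\Vect(Y;Z/B)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Take contractions $p_0:Y'\ra Y$ and $p_1:Y'\ra Y''$ as in Proposition \ref{two contractions} below. Choose ample line bundles $\shA_0$ on $Y$ and $\shA_1$ on $Y''$, and set $\shL=p_1^*\shA_1\otimes p_0^*\shA_0^{-1}$. Since $(p_0,p_1)$ is finite, $\shL$ is $p_0$-ample and $\shL^{-1}$ is $p_1$-ample.

Let $T$ be as in Theorem \ref{interval}. Choose a cocharacter $w$ such that $w$ and $-w$ lie in the interiors of maximal cones $\sigma_+$ and $\sigma_-$ of its fan. We apply Proposition \ref{cylinder} with fiber $T$, base $Y'$ and $\shL_m=\shL^{\otimes\langle m,w\rangle}$. We use the contraction $p_0$ for $\sigma_+$, the contraction $p_1$ for $\sigma_-$, and the identity for all other cones. Then (\ref{ampleness}) holds. The bundles on the resulting variety $X$ correspond to the bundles on $Y'$ that descend along both $p_0$ and $p_1$, that is, to the objects of $\Vect(Y;Z/B)$.

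(2) Cover $X$ by nonempty affine open sets $U_1,\ldots,U_n$. The refined Chow Lemma (\cite{Deligne}, Corollary 1.4) provides projective varieties $Y_i\subset\PP(V_i)$ and morphisms $f_i:Y_i\ra X$ that are isomorphisms over $U_i$. Let $Y\subset X\times\PP(\bigoplus V_i)$ be the closure of the set of $(x,[v_1,\ldots,v_n])$ with $x\in\bigcap U_i$ and $v_i$ on the line $f_i^{-1}(x)$. At any point of $Y$ with $v_i\neq0$ we have $[v_i]\in Y_i$ and $x=f_i([v_i])$. So the second projection is injective on $Y$, and $Y$ is a projective variety. The first projection $f:Y\ra X$ has generic fiber $\PP^{n-1}$, and it has a section $s_i$ over $U_i$. Hence local sections of $f_*\O_Y$ are rational functions on $X$ that are regular, and $f$ is a contraction.

Put $Z=Y\times_XY$. Let $h$ be the first projection and $Z\ra B\ra Y$ the Stein factorization of the second. Bundles pulled back from $X$ satisfy this descent condition. Conversely, suppose that $h^*\shE$ descends to $B$. Since $B\ra Y$ is finite, $h^*\shE$ is free locally over the second factor. Pulling back along $y\mapsto(y,s_if(y))$ shows that $\shE$ is free locally over $U_i$. Thus $\shE$ descends along $f$.
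\end{proof}

It remains to construct $p_0$ and $p_1$. We use the familiar device of blowing up a divisor on a subscheme to make its conormal sheaf positive. Descent is then checked on infinitesimal neighborhoods, in the spirit of \cite{PS}, Sections 1 and 2.

\begin{proposition}
\label{two contractions}
Given a descent condition on $Y$, there are contractions $p_0:Y'\ra Y$ and $p_1:Y'\ra Y''$ of projective varieties with the following properties. The morphism $(p_0,p_1)$ is finite, and a bundle $\shE$ on $Y$ lies in $\Vect(Y;Z/B)$ if and only if $p_0^*\shE$ descends along $p_1$. If $Y$ and $Z$ are normal, $Y'$ can be chosen normal.
\end{proposition}

\begin{proof}
We may assume that $Z$ is nonempty. Replacing $Z$ by the Stein factorization of $(h,g):Z\ra Y\times B$ preserves the category and the normality of $Z$, so we may assume that $(h,g)$ is finite. Choose embeddings $B\subset\PP^b$ and $Z\subset\PP^a$, the latter of codimension at least two. Then $Z$ is a closed subscheme of $Y_1=Y\times\PP^a\times\PP^b$. Let $\shI$ be its ideal.

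Choose a very ample $\shH$ on $Y_1$ such that $\shI\otimes\shH$ is globally generated. The algebra $\shA=\bigoplus_j(\shI^j/\shI^{j+1})\otimes\shH^j$ is then a quotient of a polynomial algebra over $\O_Z$, so it is a coherent sheaf on some $Z\times\Aff^l$. Serre vanishing for $Z\times\Aff^l\ra B\times\Aff^l$ gives $e_0\geq1$ with $R^1g_*(\shA\otimes\shH^e)=0$ for all $e\geq e_0$. After replacing $\shH$ by $\shH^{e_0+1}$ we have
\begin{equation}
\label{vanishing}
R^1g_*\bigl((\shI^j/\shI^{j+1})\otimes\shH^j\bigr)=0\quad\text{for all }j\geq1.
\end{equation}
Moreover, a basis $f_1,\ldots,f_n$ of $H^0(Y_1,\shI\otimes\shH)$ now embeds the blowing-up of $\shI$ into $\PP^{n-1}$. Choose $f_0\in H^0(Y_1,\shH)$ that is a nonzerodivisor on all $\shI^j/\shI^{j+1}$, $j\geq0$. This is possible because the normal cone has only finitely many associated points.

Let $Y'\subset Y_1\times\PP^n$ be the closure of the graph of $(f_0:\ldots:f_n)$. It is isomorphic to $Y_1$ away from $Z\cap\{f_0=0\}$. The projection $p_0:Y'\ra Y$ is a contraction, because the variety $Y'$ contains $Y\times(\PP^a\smallsetminus Z)\times\PP^b$ as a dense open set. Let $p:Y'\ra\PP^n\times\PP^b$ be the projection, and $p_1:Y'\ra Y''$ the contraction in its Stein factorization.

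Let $Z'\subset Y'$ be the fiber over $o=(1:0:\ldots:0)\in\PP^n$, and $\shJ$ its ideal. Over an affine open set $\Spec(R)\subset Y_1$ on which $\shH$ is trivial, $Z'$ lies in the chart $\Spec R[I/f_0]$, and $J^j=\sum_{i\geq j}I^i/f_0^i$. The map $I^j\ra J^j/J^{j+1}$, $x\mapsto x/f_0^j$ is surjective and annihilates $I^{j+1}$. If $x$ lies in its kernel, then $f_0^ex\in I^{j+1}$ for some $e$, hence $x\in I^{j+1}$ by the choice of $f_0$. Consequently
\begin{equation}
\label{conormal}
Z'=Z\quad\text{and}\quad\shJ^j/\shJ^{j+1}=(\shI^j/\shI^{j+1})\otimes\shH^j.
\end{equation}

For a point $(y,(x_0:\ldots:x_n))$ of $Y'\smallsetminus Z'$, the pair $(y,(x_1:\ldots:x_n))$ lies on the blowing-up of $\shI$, so $y$ is determined by the $x_i$. Thus $p$ is finite over the complement of $\{o\}\times\PP^b$, and $p_1$ is an isomorphism there. On $Z'$, the maps $p_0$ and $p$ are $h$ and $(o,g)$. It follows that $(p_0,p_1)$ is finite.

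Since $Y''\ra\PP^n\times\PP^b$ is affine and $g$ is a contraction, $Z'\ra Y''$ factors over $g$. So if $\shE'=p_0^*\shE$ descends along $p_1$, then $h^*\shE$ descends along $g$.

Conversely, suppose that $h^*\shE$ descends along $g$. Fix a closed point of $\{o\}\times B$, and an affine neighborhood $U\subset\PP^n\times\PP^b$ such that $\shE'$ is free on $Z'\cap p^{-1}(U)$. By (\ref{vanishing}) and (\ref{conormal}), a basis lifts successively to all infinitesimal neighborhoods. By the Theorem on Formal Functions, the basis is then the restriction of sections of $\shE'$ over $p^{-1}(U)$. As $p$ is proper, these sections form a basis after shrinking $U$ around the given point. Hence $\shE'$ descends along $p_1$.

Finally, suppose that $Y$ and $Z$ are normal, and replace $Y'$ and $Y''$ by their normalizations. Then $p_0$ and $p_1$ are still contractions, $(p_0,p_1)$ is still finite, and a bundle that descended before still descends. The normalization is an isomorphism near the generic points of $Z'$, where $f_0\neq0$. Since $Z'$ is normal, its inclusion lifts to the normalization. Therefore descent along $p_1$ still implies descent along $g$.
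\end{proof}

%===========================================================
\section{Quotient stacks}
\label{Stacks}

Let $G$ be a reductive group, $R$ and $R'$ two representations, and $W\subset\PP(R)\times\PP(R')$ a normal $G$-stable closed subvariety. Let $W^{ss}\subset W$ be the preimage of the semistable locus of $\PP(R)$. We assume that it is nonempty and put $\shS=[W^{ss}/G]$. For $R'=k$ this is the usual stack of geometric invariant theory, for $R=k$ it is $[W/G]$, and for $R=R'=k$ it is $BG$.

\begin{theorem}
\label{stacks}
There are a normal projective variety $Y$, a morphism $Y\ra\shS$ and a descent condition with $Z$ normal, such that pullback is an equivalence $\Vect(\shS)\ra\Vect(Y;Z/B)$.
\end{theorem}

\begin{proof}
{\bf Step 1:} We first pass to a stack with finite stabilizers. Embed $G\subset\GL_r$ so that a maximal torus of $G$ is diagonal, and let $\Fl$ be the variety of complete flags in $k^r$. For $n\geq r$ let $V$ be the sum of $n$ copies of $k^r$ and $n$ copies of its dual. Let $\PP^\circ\subset\PP(V)$ be the open set where the vectors span $k^r$ and the covectors span the dual. Its complement has codimension $n-r+1$. The points of $\PP^\circ$ are stable, because they have components of positive and of negative weight for every nontrivial one-parameter subgroup.

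We claim that for a suitable linearized ample sheaf on $W\times\PP(V)\times\Fl$, all semistable points are stable, and that they form an open set $P$ with
\begin{equation}
\label{sandwich}
W^{ss}\times\PP^\circ\times\Fl\ \subset\ P\ \subset\ W^{ss}\times\PP(V)\times\Fl.
\end{equation}
We use the Hilbert--Mumford criterion (\cite{GIT}, Theorem 2.1). Let $\mu_1,\mu_2,\mu_3$ be the weight functions for $\O(1)$ on $\PP(R)$, $\PP(V)$, $\PP(R')$. Let $\mu_4$ be the one for the ample sheaf on $\Fl$ given by a regular dominant weight $\chi$ of $\GL_r$. Subdivide the cocharacter space of the maximal torus of $G$ into finitely many strictly convex rational cones, on each of which the order of the weights of $R,V,R'$ is fixed. All functions $\mu_i(x,-)$ are linear on these cones, whatever $\chi$ is. Let $\Lambda$ be the finite set of primitive ray generators. It then suffices to test (semi)stability of a point on its $G$-translates and on $\lambda\in\Lambda$.

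Up to sign, $\mu_4(x,\lambda)$ equals $\langle w\chi,\lambda\rangle$ for some permutation $w\in S_r$. Choose $\chi$ so that these numbers are nonzero for all $\lambda\in\Lambda$. The $\mu_i(x,\lambda)$ with $\lambda\in\Lambda$ take only finitely many integer values. For large $e$, the sum $e^3\mu_1+e^2\mu_2+e\mu_3+\mu_4$ is therefore never zero, and it has the sign of its first nonzero term. The ample sheaf with this weight function has the required properties.

Put $\shY=[P/G]$. The projection $\shY\ra\shS$ is surjective by (\ref{sandwich}).

\medskip
{\bf Step 2:} Next we define the descent condition. Apply Step 1 with $n=r$, followed by Lemma \ref{covers} below. This gives a normal projective variety $Y_0$ and a surjection $Y_0\ra\shS$, corresponding to a $G$-torsor $Q\ra Y_0$ and an equivariant surjection $Q\ra W^{ss}$.

Now apply Step 1 afresh, with $n-r+1\geq\dim(Y_0)+5$. From here on $V$, $\PP^\circ$, $P$ and $\shY$ refer to this choice. Twist the bundle $Q\times^GV$ by a line bundle so that it becomes globally generated, and take three general sections. Since $n-r+1>\dim(Y_0\times\PP^2)$, every nontrivial linear combination of them is nowhere zero and takes values in $\PP^\circ$. So they define a family of planes $Y_0\times\PP^2\subset Q\times^G\PP^\circ$. Let $B_2$ be its fiber product over $Y_0$ with $Q\times^G\Fl$. This is a normal projective variety, with a contraction to $Y_0$ and a morphism to $\shY$.

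By Lemma \ref{covers} there is a flat surjection $B_1\ra\shY$ from a normal projective variety. Applying the lemma once more, we get $f:Y\ra\shY$ such that the schemes $Z_i=Y\times_\shY B_i$ are normal for $i=1,2$. We impose the descent condition
$$
Y\longleftarrow Z_1\sqcup Z_2\lra B_1\sqcup Y_0.
$$
Bundles pulled back from $\shS$ satisfy it.

\medskip
{\bf Step 3:} Finally we verify the equivalence. By (\ref{sandwich}) and the codimension estimate, the direct image of $\O_P$ on $W^{ss}$ is the structure sheaf. Hence pullback along $\shY\ra\shS$ is fully faithful, and so is pullback along $f$. Both reflect exactness, since the morphisms are surjective.

Let $\shE$ satisfy the descent condition. The map $Z_1\ra B_1$ is a faithfully flat base change of $f$, so $\shE=f^*\shE'$ for a bundle $\shE'$ on $\shY$. Since $Z_2\ra B_2$ is a contraction, the pullback of $\shE'$ to $B_2$ descends to $Y_0$. Regard $\shE'$ as an equivariant bundle on $P$. Then for every closed point $w\in W^{ss}$ there is a plane $\Pi_w\subset\PP^\circ$ such that $\shE'$ is trivial on $\{w\}\times\Pi_w\times\Fl$.

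Lemma \ref{horrocks} below, with $S=\{w\}\times\Fl$, shows that $\shE'$ is trivial on all of $\{w\}\times\PP^\circ\times\Fl$. We may thus apply it again, with $S=W^{ss}\times\Fl$ and any fixed plane in $\PP^\circ$. Together with $(*)$, this shows that on $W^{ss}\times\PP^\circ\times\Fl$ the bundle $\shE'$ is isomorphic to the pullback of a bundle on $W^{ss}$. The isomorphism extends to the normal variety $P$, as the complement has codimension at least two.

Write $\phi:\shY\ra\shS$ for the projection. We have shown that, after the faithfully flat base change $W^{ss}\ra\shS$, the sheaf $\phi_*\shE'$ is locally free of finite rank and $\phi^*\phi_*\shE'\ra\shE'$ is bijective. The same then holds over $\shS$.
\end{proof}

Combining this with Theorem \ref{main} gives:

\begin{corollary}
\label{stacks realized}
There is a normal proper variety $X$ with $\Vect(X)\simeq\Vect(\shS)$.
\end{corollary}

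Two lemmas are still to be proved. The first follows the method by which Kresch and Vistoli \cite{KV} construct finite flat covers of stacks, except that we stop cutting while the fibers are still connected.

\begin{lemma}
\label{covers}
Let $\shY=[P/G]$ be as in Step 1, and let $B\ra\shY$ be a morphism from a normal projective scheme, possibly empty. Then there are a normal projective variety $Y$ and a proper flat surjection $f:Y\ra\shY$ such that $\O_\shY=f_*\O_Y$ holds after any base change, and $Y\times_\shY B$ is a normal projective scheme.
\end{lemma}

\begin{proof}
Let $d$ be the dimension of the projective geometric quotient $P/G$. Let $\PP^l$ be the projective space of the representation $(k^r\oplus k)^{\oplus(2d+2)}$. No element $s\neq1$ of $G$ acts by a scalar on $k^r\oplus k$, so its fixed locus in $\PP^l$ has codimension at least $2d+2$.

If we give $\PP^l$ a small weight in the polarization, then $P\times\PP^l$ is both the stable and the semistable locus, as in Step 1. So $M=(P\times\PP^l)/G$ is a normal projective variety. The points with nontrivial stabilizer form a closed subset $\Sigma\subset M$ of dimension at most $d+l-(2d+2)$. Outside $\Sigma$, the map from $\shY'=[(P\times\PP^l)/G]$ to $M$ is an isomorphism.

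Let $Y\subset M$ be the intersection of $l-d-1$ general hyperplanes. It misses $\Sigma$, so it is a closed substack of the $\PP^l$-bundle $\shY'\ra\shY$. Each hyperplane lowers the dimension of all fibers over $P/G$. Indeed, at each stage the components of these fibers have dimension greater than $d$. So containing a given component imposes more than $d$ conditions on a hyperplane, whereas the fibers vary in a family of dimension $d$.

The fibers of $f:Y\ra\shY$ are thus complete intersections of dimension $d+1$ in $\PP^l$. Hence $f$ is flat and its fibers have $h^0(\O)=1$. This gives the assertion on $f_*\O_Y$, and shows that $Y$ is connected. In characteristic zero, the general member of a base point free linear system on a normal scheme is normal. Applying this on $M$ and on the projective bundle $\shY'\times_\shY B$ completes the proof.
\end{proof}

The second lemma is a relative form of Horrocks's theorem that a bundle on $\PP^3$ which is trivial on a plane is trivial (\cite{OSS}, Chapter I, Theorem 2.3.2).

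\begin{lemma}
\label{horrocks}
Let $l\geq5$, let $\PP^\circ\subset\PP^l$ be an open set whose complement has codimension at least five, and let $\Pi\subset\PP^\circ$ be a plane. Let $S$ be a normal variety, and $\shE$ a vector bundle on $S\times\PP^\circ$ that is trivial on $\{s\}\times\Pi$ for every closed point $s$. Then $\shE$ is the pullback of a bundle on $S$.
\end{lemma}

\begin{proof}
The $3$-spaces containing $\Pi$ are parametrized by $\PP^{l-3}$. Those lying in $\PP^\circ$ form an open set $U$ whose complement has codimension at least two. Let $\tilde U\ra U$ be the corresponding $\PP^3$-bundle. By Horrocks's theorem and $(*)$, the pullback of $\shE$ to $S\times\tilde U$ descends to $S\times U$. A point $x\in\Pi$ gives a section of $\tilde U\ra U$, which shows that the descended bundle is the pullback of $\shE|S\times\{x\}$. Thus $\shE$ and the pullback of $\shE|S\times\{x\}$ are isomorphic outside a subset of codimension at least two in $S\times\PP^\circ$. The isomorphism extends by normality.
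\end{proof}

%===========================================================
\section{Representations of algebraic groups}
\label{Groups}

Let $G$ now be an arbitrary affine algebraic group, and $\Rep(G)$ its category of finite-dimensional representations. Exact $k$-linear tensor functors $\Rep(G)\ra\Vect(X)$ are precisely the functors $V\mapsto Q\times^GV$ given by $G$-torsors $Q\ra X$ (\cite{DM}, Theorem 3.2). We call a torsor \emph{exhaustive} if this functor is an equivalence.

\begin{theorem}
\label{groups}
The following are equivalent:
\begin{enumerate}
\item Some proper scheme carries an exhaustive $G$-torsor.
\item Some proper variety carries an exhaustive $G$-torsor.
\item Every homomorphism $G^0\ra\GG_a$ is trivial.
\end{enumerate}
If $G$ is reductive, the variety in (2) can be chosen normal.
\end{theorem}

\begin{proof}
The reductive case is Corollary \ref{stacks realized} for $\shS=BG$, and (2) clearly implies (1).

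Assume (1), with torsor $Q\ra X$, and consider the finite \'etale covering $X'=Q/G^0$. Its structure sheaf is associated with the algebra of functions on $G/G^0$. The modules over this algebra in $\Rep(G)$ form the category $\Rep(G^0)$, and those in $\Vect(X)$ form $\Vect(X')$. So the $G^0$-torsor $Q\ra X'$ is exhaustive. In particular $H^0(X',\O_{X'})=k$, and $\Pic(X')$ is the character group of $G^0$, which is finitely generated. The identity component of the Picard scheme is smooth and has a divisible group of $k$-points, hence it is trivial. Thus $H^1(X',\O_{X'})=0$. It follows that every extension of the trivial representation of $G^0$ by itself splits, which is (3).

Now assume (3). Choose a Levi decomposition $G=U\rtimes L$, with $U$ unipotent and $L$ reductive. Let $\lieu\subset\lieg$ be the Lie algebras of $U$ and $G$.

\medskip
{\bf Claim 1:} The category $\Rep(G)$ is the category of pairs $(V,\theta)$, where $V\in\Rep(L)$ and $\theta:\lieu\ra\End(V)$ is an $L$-equivariant homomorphism of Lie algebras.
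Such a pair is a $\lieg$-module. By (3), the abelianization of $G^0$ is a torus, so $\lieu\subset[\lieg,\lieg]$. The intersection of $[\lieg,\lieg]$ with the radical of $\lieg$ acts by nilpotent operators on every finite-dimensional module (\cite{Bourbaki}, \S5, no.\ 3, Th\'eor\`eme 1). So $\theta$ exponentiates to an algebraic action of $U$, and the claim follows.

\medskip
By Theorem \ref{stacks} there are a projective variety $Y$, an $L$-torsor on $Y$ and a descent condition with $\Rep(L)=\Vect(Y;Z/B)$. We shall attach infinitesimal loops to $Y$ whose monodromy is $\theta$.

Let $\lieu_Y$ be the bundle of Lie algebras associated with $\lieu$, and $A$ the first infinitesimal neighborhood of its zero section, so that $\O_A=\O_Y\oplus\lieu_Y^\vee$. Put $P=\PP(\O_Y\oplus\O_Y\oplus\lieu_Y)$, and consider the $Y$-morphism
$$
\ell:A\times\PP^1\lra P,\qquad(x,(s:t))\longmapsto(s:t:tx).
$$
At $t=0$ it factors over a section $Y\subset P$, and at $s=0$ it is a closed embedding of $A$, disjoint from this section. Let $Y^+$ be obtained from $P$ by pinching $D=Y\sqcup A$ along the finite map $D\ra Y$. By \cite{Ferrand}, Th\'eor\`emes 5.4 and 2.2, this is a variety containing $Y$, the map $P\ra Y^+$ is finite and birational, and a bundle on $Y^+$ amounts to bundles on $P$ and on $Y$ with an isomorphism of their pullbacks to $D$. The sheaf $\O_P(1)$ is trivialized on $D$ by $s+t$, so it comes from $Y^+$. Twisting by a sufficiently ample sheaf on $Y$, we see that $Y^+$ is projective.

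We impose three descent conditions on $Y^+$. The first is $Y^+\leftarrow P\ra Y$. A bundle satisfying it amounts to a bundle $\shE$ on $Y$ together with an automorphism $\rho$ of $\shE_A$, namely the monodromy along the family of loops $\ell:A\times\PP^1\ra Y^+$. The second is $Y^+\supset Y\leftarrow Z\ra B$. It says that $\shE$ is associated with some $V\in\Rep(L)$.

For the third, put $A'=A\times_YA$, with projections $x,y:A'\ra A$. The bracket defines a morphism $[x,y]:A'\ra A$, because any product of two of its coordinates vanishes on $A'$. Let $C$ be a cycle of five projective lines. Mapping its components by the loops $\ell$ with parameters $x,y,x,y,[x,y]$, in suitable order and orientation, gives a morphism $A'\times C\ra Y^+$ with monodromy
$$
\rho(x)\rho(y)\rho(x)^{-1}\rho(y)^{-1}\rho([x,y])^{-1}.
$$
The third condition is $Y^+\leftarrow A'\times C\ra A'$. Given the first, it says that this automorphism of $\shE_{A'}$ is the identity.

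\medskip
{\bf Claim 2:} The bundles on $Y^+$ satisfying the three conditions form the category $\Rep(G)$.
Setting $x=y=0$ in the third condition gives $\rho(0)=1$. Hence $\rho=1+\theta$ for a linear map $\theta:\lieu_Y\ra\underline{\End}(\shE)$. On $A'$ we have
$$
(1+\theta(x))(1+\theta(y))(1-\theta(x))(1-\theta(y))=1+[\theta(x),\theta(y)].
$$
So the third condition means precisely that $\rho=1+\theta$ with $\theta$ a homomorphism of Lie algebras. Since $\Rep(L)\ra\Vect(Y)$ is fully faithful, $\theta$ is the same as an $L$-equivariant homomorphism $\lieu\ra\End(V)$. Morphisms of bundles on $Y^+$ are the $L$-linear maps commuting with $\theta$. The tensor product has the operator $\theta\otimes1+1\otimes\theta'$, and exactness is tested on the underlying vector spaces. Claim 1 now gives Claim 2.

\medskip
Theorem \ref{main} provides a proper variety $X$ with $\Vect(X)\simeq\Rep(G)$, which proves (2).
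\end{proof}

\begin{remark}
Additive quotients of $G^0$ also obstruct the representability of functors of homomorphisms from $G$, as shown by Cotner \cite{Cotner}.
\end{remark}

\begin{remark}
If $G$ is a parabolic subgroup of a connected reductive group $H$, then $BG=[(H/G)/H]$, and Corollary \ref{stacks realized} gives a normal variety. We do not know whether normality can be achieved for all groups satisfying (3).
\end{remark}

%===========================================================
\section{Examples and $K$-groups}
\label{Examples}

A connected semisimple group has only finitely many representations of each dimension, and the smallest nontrivial representation of $\SL_r$ has dimension $r$. Theorem \ref{groups} translates this as follows.

\begin{corollary}
For each $r\geq2$ there is a normal proper variety $X$ with these properties. All bundles of rank less than $r$ are trivial, and some bundle of rank $r$ is not. There are infinitely many indecomposable bundles, but only finitely many of each rank. Every short exact sequence of bundles splits, so $H^1(X,\shE)=0$ for every bundle $\shE$.
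\end{corollary}

Let $K^\circ(X)_\naif$ be the Grothendieck ring of the exact category $\Vect(X)$, and $K^\circ(X)$ that of perfect complexes. The natural map between them is bijective in the presence of an ample family of line bundles (\cite{TT}, Corollary 3.9).

\begin{corollary}
\label{K-groups}
There are a normal proper variety $X$ and a line bundle $\shL$ such that every vector bundle on $X$ is a direct sum of powers of $\shL$, with uniquely determined exponents. We have $K^\circ(X)_\naif=\ZZ[t,t^{-1}]$ with $t=[\shL]$, and the map
$$
K^\circ(X)_\naif\lra K^\circ(X)
$$
is neither injective nor surjective.
\end{corollary}

\begin{proof}
Let $X_0$ be a normal proper variety with an exhaustive $\GG_m$-torsor, and put $X=X_0\times T$, with $T$ as in Theorem \ref{interval}. By $(*)$ we have $\Vect(X)=\Vect(X_0)=\Rep(\GG_m)$. This gives the description of the bundles and of $K^\circ(X)_\naif$.

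Choose an open covering $U_1,\ldots,U_n$ of $X$ on which $\shL$ is trivial. By the localization theorem (\cite{TT}, Theorem 7.4), the class $[\shL]-1\in K^\circ(X)$ is represented, for each $i$, by a perfect complex that is acyclic on $U_i$. The tensor product of these $n$ complexes is acyclic. So the nonzero element $(t-1)^n$ lies in the kernel.

Let $y\in T$ be a smooth closed point. The sheaf $\O_{X_0\times\{y\}}$ is perfect, and its restriction to a fiber $\{x\}\times T$ has rank zero and Euler characteristic one. For a class coming from vector bundles, these two numbers agree. Hence the map is not surjective.
\end{proof}

In particular, elements of rank zero in $K^\circ(X)_\naif$ need not be nilpotent, although $X$ is noetherian of finite dimension.

%===========================================================
\end{document}
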